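\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}

\newcommand{\on}{\operatorname}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\BA}{{\mathbb A}}
\newcommand{\OO}{{\mathbb O}}
\newcommand{\bO}{{\mathbf O}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\bz}{{\mathbf z}}
\newcommand{\bD}{{\mathbf D}}
\newcommand{\GO}{{G(\bO)}}
\newcommand{\TO}{{T(\bO)}}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\LG}{{\check G}}
\newcommand{\LT}{{\check T}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CK}{{\mathcal K}}
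\newcommand{\CN}{{\mathcal N}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sT}{{\mathsf T}}
\newcommand{\ch}{\on{ch}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Perf}{\on{Perf}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\vac}{{\mathrm{vac}}}

\begin{document}

\title{Hochschild homology of affine Grassmannian and arcs in the Toda lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{}
Fix a simply connected almost simple complex group $G$, with Cartan torus $T$,
Weyl group $W$ and Langlands dual group $\LG\supset\LT$. Put $\bO=\BC[[t]]$,
$\bF=\BC((t))$ and $\Gr_G=G(\bF)/\GO$. The derived category $\CD_G$ of
$\GO$-equivariant coherent sheaves on $\Gr_G$ is monoidal under convolution; it is
the derived \emph{coherent Satake category}. Bezrukavnikov, Finkelberg and
Mirkovi\'c \cite{bfm} identified its Grothendieck ring with the ring of functions on
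a smooth symplectic variety $\fB$. This variety is a multiplicative version of the
universal centralizer of $\LG$, that is, of the partially compactified phase space of
the Toda lattice. Their theorem became the model for the definition of Coulomb
branches \cite{bfn}.

The category $\CD_G$ is far from semisimple, and its Grothendieck ring forgets the
morphisms. The invariant which receives the traces of all endomorphisms, of all
cohomological degrees, is the Hochschild homology. For the mixed affine Hecke
category it coincides with the Grothendieck ring \cite{bchn}. For $\CD_G$ it is much
larger, and we compute it. If $J\fB$ is the scheme of \emph{arcs} in $\fB$, then
there is an isomorphism of algebras
$$HH_{-\bullet}(\CD_G)\simeq\Omega^\bullet(J\fB).$$
The Connes differential becomes contraction with the vector field translating an arc
along itself. Both sides are graded by loop rotation, and the part of weight zero is
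the theorem of \cite{bfm}. The subcategory of representations of $\GO$ accounts for
the forms on the arcs in the base $T/W$ of the Toda system. That part is the strong
Macdonald conjecture, proved by Fishel, Grojnowski and Teleman \cite{fgt}. Both of
these theorems are used in our proof.

The proof gives a second result. For \emph{every} $g\in\GO$ we compute the coherent
homology of the derived affine Springer fiber $\Gr_G^g$. It depends only on the
characteristic polynomial of $g$, and it is the space of differential forms on the
group of $\bO$-points of the corresponding fiber of $\fB$. In particular, the structure
sheaf of $\Gr_G^g$ has no cohomology in positive degrees. No regularity or
semisimplicity is required of $g$.

These results should be compared with several earlier ones. Traces of categorified
quantum groups are current algebras \cite{svv}, \cite{bhlw}, which is another instance
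of arcs arising from Hochschild homology. L\"owit \cite{lo} studied the trace map for
affine Schubert varieties in positive characteristic, after perfection. Our second
result is a local analogue of Arinkin's computation of the cohomology of compactified
Jacobians \cite{ar}; for the relation between fixed point schemes and equivariant
cohomology see also \cite{hr}. Finally, the shape of the answer is the one suggested by
the holomorphic-topological twist of three-dimensional theories \cite{cdg}, if the
pure gauge theory is replaced by the sigma model into its Coulomb branch.

We do not obtain a description of the category $\CD_G$ itself. Nor do we prove the
Langlands duality conjectured in \cite{bfm} for sheaves on the cotangent bundle of
$\Gr_G$.

\subsection{Sources of the method}
The reduction to a torus through a bimodule is that of \cite[6.3]{bfm}. The pairing of
homology with characteristic classes, which act as invariant vector fields, goes back to
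Ginzburg \cite{g} and \cite[Remark 2.13]{bfm}. The flatness argument of \cite{bfm} is
not available, since the contributions of the individual orbits to Hochschild homology
are no longer concentrated in one degree. We replace it by
Proposition~\ref{vacuum}, which says that an algebra of higher characteristic classes
accounts for the whole difference between Hochschild homology and $K$-theory.

\section{Notations and statements of the results}

All functors and fiber products are derived. Grothendieck groups have complex
coefficients.

\subsection{The algebra}
For a connected reductive group $H$ we write $\Gr_H$ as a union of projective
subschemes $Z$ stable under $H(\bO)$ and loop rotation. We keep the nilpotents, which
are present if $H$ has a central torus. The dg category $\CD_H$ is the colimit of
$D^bCoh^{H(\bO/t^m)}(Z)$ under direct images in $Z$ and inflation in $m$. See
\cite{bfm}, \cite{cw} for the convolution. Hochschild homology commutes with filtered
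colimits and has a K\"unneth map, so convolution makes
$$\CH_H=\bigoplus_i\CH_H^i,\qquad \CH^i_H=HH_{-i}(\CD_H),$$
an associative algebra. We denote the Connes differential by $B$. Loop rotation gives
a second grading, by \emph{weight}. We normalize it so that $t$ has weight $-1$. Then
the functions on $H(\bO)$ have nonnegative weights.

\subsection{The Toda phase space}\label{toda}
Let $\fc=T/W$. The ring $\BC[\fc]$ is freely generated by the characters
$\chi_1,\dots,\chi_r$ of the fundamental representations $V_1,\dots,V_r$. Let
$\Delta\in\BC[\fc]$ be a reduced equation of the discriminant. Put
$K=K^\GO(\Gr_G)$. We use the following from \cite[2.7, 2.8, 2.15, 6.1--6.3]{bfm}.

The algebra $K$ is commutative and free over $\BC[\fc]$. Its spectrum $\fB$ (denoted
$\fB^\LG_G$ in \cite{bfm}) is smooth and symplectic, and the projection
$\varpi\colon\fB\to\fc$ is smooth. Localization to $\Gr_T$ identifies the open part
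$\{\Delta\ne0\}$ with $(\LT\times T^{reg})/W$, with its standard symplectic form. Near
a general point of a component of $\{\alpha=1\}\subset T$, the variety
$\fB\times_\fc T$ is obtained from $\LT\times T$ by adjoining the function
$(\check\alpha-1)/(\alpha-1)$.

We record three consequences.

(i) The fiber of $\varpi$ over a general point of a component of the discriminant is
$\on{Ker}(\check\alpha)\times\BA^1$. It is connected, because a coroot is primitive in
the coroot lattice.

(ii) Over $T^{reg}$ the map $R\Gamma\colon K\to\BC[\fc]$ is evaluation at $1\in\LT$.
So it is a ring homomorphism, and defines a section $e\colon\fc\to\fB$.

(iii) The Hamiltonian vector fields $v_1,\dots,v_r$ of $\chi_1,\dots,\chi_r$ commute and
form a basis of the vertical vector fields on $\fB$. On $\LT\times T$ they are given,
with a suitable sign convention, by
\begin{equation}\label{field}
v_j(\lambda)=\Big(\sum_\chi\langle\chi,\lambda\rangle\,\chi\Big)\cdot\lambda .
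\end{equation}
Here $\lambda$ is a character of $\LT$, and $\chi$ runs through the weights of $V_j$
with multiplicities.

\subsection{Arcs}
For a smooth affine variety $Y$ let $JY$ be its arc scheme. Let
$\sA(Y)=\Omega^\bullet(JY)$ be the graded commutative algebra of algebraic differential
forms on $JY$, with $i$-forms in degree $i$ and with no differential. A function $f$ on
$Y$ has Taylor coefficients $f_k\in\BC[JY]$, $k\geq0$. We give $f_k$ the weight $k$,
and $df_k$ the weight $k+1$.

Let $\bD$ be the graded formal disc with ring of functions $\BC[[z]][dz]$, where $dz$
has degree $-1$. The generating series
$$f(\bz)=\sum_{k\geq0}z^k(f_k+dz\cdot df_k)$$
identify $\sA(Y)$ with the ring of functions on the graded scheme of maps $\bD\to Y$.
Contraction with the translation vector field is the derivation $\iota$ with
$\iota(df_k)=(k+1)f_{k+1}$. It is characterized by $(d_z+\iota)f(\bz)=0$, where $d_z$
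is the de Rham differential in $z$.

\begin{thm}\label{main}
a) The algebra $\CH_G$ is graded commutative. The Chern character identifies
$K=\BC[\fB]$ with its part of weight zero.

b) This identification extends to an isomorphism of bigraded algebras
$\CH_G\simeq\sA(\fB)=\Omega^\bullet(J\fB)$.

c) The isomorphism takes the Connes differential to $\iota$.
\end{thm}

\subsection{Affine Springer fibers}\label{trace}
Let an affine algebraic group $\Gamma$ act on a projective scheme $Z$. Let
$$I_Z=(\Gamma\times Z)\times_{Z\times Z}Z\overset{\pi}{\longrightarrow}\Gamma$$
be the family of derived fixed point schemes $Z^g$, and put
$\CK_Z=\pi_*\pi^!\CO_\Gamma$. This complex is equivariant under conjugation. Its fiber
at $g$ is $R\Gamma(Z^g,\omega)=R\Gamma(Z^g,\CO)^*$. The trace formula (see \cite{bn},
\cite{bchn}) says that
$$HH_\bullet(D^bCoh^\Gamma Z)=R\Gamma(\Gamma/\Gamma,\CK_Z).$$
It is compatible with proper direct images, with change of the group, and with the
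action of $HH_\bullet(\Perf^\Gamma Z)$ through $R\Gamma(I_Z/\Gamma,\CO)$.

Passing to the colimit over $Z\subset\Gr_G$ we get an equivariant complex $\CK=\CK_G$
on $\GO$, graded by weight, with $\CH_G=H^\bullet(\GO/\GO,\CK)$. Its fiber at
$g\in\GO$ is
$$\CK_g=R\Gamma(\Gr_G^g,\omega)=\varinjlim_Z R\Gamma(Z^g,\CO)^*.$$
Let $a\in J\fc$ be the image of $g$, and let $\fB_a(\bO)$ be the fiber of
$J\fB\to J\fc$ over $a$.

\begin{thm}\label{fibers}
The equivariant complex $\CK$ is a direct sum of shifts of the structure sheaf. For
every $g\in\GO$ and every integer $i$ there is a canonical isomorphism
$$H^i(\Gr_G^g,\omega)\simeq\Omega^i\big(\fB_a(\bO)\big).$$
In particular $\varprojlim_ZH^i(Z^g,\CO)=0$ for $i>0$.
\end{thm}

\begin{rem}
Suppose that $g=\exp\gamma$, where $\gamma\in\fg(\bO)$ is nilpotent modulo $t$. By the
blow-up description of the universal centralizer \cite[2.8]{bfm}, $\fB_a(\bO)$ is then
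the centralizer in $\LG(\bO)$ of the $\bO$-point of the Kostant slice of $\check\fg$
with the same invariants as $\gamma$.
\end{rem}

\subsection{Two theorems of Fishel, Grojnowski and Teleman}\label{FGT}
We use the following results of \cite{fgt}; for the first see also \cite{ft}.

(I) Let $H$ be connected reductive. Then
$\sA(\fh/\!/H)\simeq H^\bullet(H(\bO),\BC[\fh(\bO)])$. For an invariant polynomial $f$,
the isomorphism sends $f_k$ to the $k$-th coefficient of $f(x(t))$. It sends $df_k$ to
the Lie algebra cocycle whose value on $\xi$ is the $k$-th coefficient of
$\langle df(x(t)),\xi'(t)\rangle$.

(II) Let $H$ be semisimple and simply connected. The Hodge cohomology
$\prod H^q(\Gr_H,\Omega^p)$ is a completed free graded commutative algebra. For each
exponent $m$ its generators include a copy of $\BC[[t]]$ in $H^m(\Omega^m)$ and a copy
of $\BC[[t]]dt$ in $H^m(\Omega^{m+1})$, and there are no others. The part of weight
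zero is the ordinary cohomology of $\Gr_H$.

The ind-scheme $\Gr_H$ is formally smooth, also in the derived sense \cite{gr1}. So by
the Hochschild--Kostant--Rosenberg theorem its Hodge cohomology is
$\varprojlim_ZHH_\bullet(\Perf Z)$, and $B$ is the de Rham differential.

\section{Calculations for a torus}

\subsection{Families over the disc}
A compatible system of objects of $\Perf(\BC[z]/z^n)\otimes\mathcal C$, $n\geq1$, has a
Chern character in $HH_\bullet(\mathcal C)[[z]][dz]$. It is killed by $d_z+B$, and it is
multiplicative in tensor products. For instance, a representation $V$ of $H$ gives the
family $V_z$ of representations of $H(\bO)$, in which $h$ acts by $h(z)$. We write
$\chi_V$ for the character of $V$, and $\Rep H(\bO)$ for the bounded derived category of
finite dimensional representations.

\begin{prop}\label{base}
Let $H$ be $G$ or a torus. The assignment $\chi_V(\bz)\mapsto\ch(V_z)$ defines an
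isomorphism
$$\sA(H/\!/H)\simeq HH_\bullet(\Rep H(\bO))=H^\bullet(H(\bO),\BC[H(\bO)]),$$
which takes $\iota$ to $B$.
\end{prop}

\begin{proof}
The target is graded commutative, and $B$ is a derivation of it. So the homomorphism
exists and takes $\iota$ to $B$. The Atiyah class of $V_z$ in the direction of $z$ is the
cocycle $h\mapsto h'(z)h(z)^{-1}$. Hence the two components of $\ch(V_z)$ are the
function $\on{tr}_Vg(z)$ and, up to sign, the cocycle
$\xi\mapsto\on{tr}_V(g(z)\xi'(z))$.

In each weight the target is computed by a finite complex of finitely generated
$\BC[H/\!/H]$-modules, the relative Chevalley complex. So it suffices to check
bijectivity after completion at the class of a semisimple element $s$. Let $H_s$ be its
centralizer, which is connected. Luna's slice theorem and the map $x\mapsto s\exp x$
identify the completion of $H/H$ along the fiber over the class of $s$ with the
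completion of $\fh_s/H_s$ along the nilpotent cone. The same holds for arcs, since their
formation commutes with \'etale base change. Our homomorphism becomes the one
in~\ref{FGT}(I) for $H_s$.
\end{proof}

\subsection{Tautological classes}\label{taut}
Let $V$ be a representation of a connected reductive group $H$. A point of $\Gr_H$ gives
a lattice $\Lambda\subset V(\bF)$; put $\Lambda_0=V(\bO)$. For $N\gg0$ the quotient
$t^{-N}\Lambda_0/\Lambda$ is an equivariant vector bundle on $Z$ with an endomorphism
$t$. It defines a functor from $\Perf\BC[t]$ to equivariant perfect complexes on $Z$,
and so a map on Hochschild homology. Subtracting the same map for
$t^{-N}\Lambda_0/\Lambda_0$ we get
$$c_V\colon\ \BC[t]\oplus\BC[t]dt=HH_\bullet(\BC[t])\longrightarrow
HH_\bullet(\Perf^{H(\bO)}Z).$$
By additivity of Hochschild homology, $c_V$ does not depend on $N$ and is compatible with
enlarging $Z$. It takes $d$ to $B$. The classes $c_V(t^k)$ and $c_V(t^{k-1}dt)$ have
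weight $-k$, and they act on $\CH_H$. We abbreviate $c_{V_j}$ to $c_j$.

Let $v$ be a vector field on $Y$ and let $\eta\in\BC[t]\oplus\BC[t]dt$. We denote by
$\eta v$ the derivation of $\sA(Y)$ given by
$f(\bz)\mapsto\eta(z)\cdot(vf)(\bz)$.

\begin{lem}\label{torus}
There is an isomorphism of algebras $\CH_T\simeq\sA(\LT\times T)$ with the following
properties.

a) It takes $B$ to $\iota$.

b) The map induced by $R\Gamma\colon\CD_T\to\Rep\TO$ is restriction to $\{1\}\times T$.

c) The class $c_j(\eta)$ acts by the derivation $\eta v_j$, with $v_j$ as
in~\eqref{field}.
\end{lem}

\begin{proof}
The ind-finite commutative group $\Gr_T$ is Cartier dual to $\LT(\bO)$ \cite{cc}, and
$\TO$ acts on it trivially. So $\CD_T$ is monoidally equivalent to
$\Rep(\LT\times T)(\bO)$, and we apply Proposition~\ref{base}. This gives a). It also
gives b), since $R\Gamma$ forgets the action of $\LT(\bO)$.

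Under the duality the point $(t-z)^\lambda$ of $\Gr_T$ is the character $\lambda_z$. Hence
$\prod_i\lambda_i(\bz_i)$ is the Chern character of the family of skyscraper sheaves at
the points $\prod_i(t-z_i)^{\lambda_i}$. Restrict the virtual bundle of~\ref{taut} for a
character $\chi$ to this family. It is a sum of lines, on the $i$-th of which $t$ acts by
$z_i$ and $\TO$ acts by $\chi_{z_i}$. The multiplicity of the $i$-th line is
$\langle\chi,\lambda_i\rangle$. Therefore $c_\chi(\eta)$ multiplies
$\prod_i\lambda_i(\bz_i)$ by
$$\sum_i\langle\chi,\lambda_i\rangle\,\eta(z_i)\,\chi(\bz_i).$$
The coefficients of such products span $\sA(\LT)$, and the action is $\sA(T)$-linear.
Summing over the weights of $V_j$ gives c).
\end{proof}

\section{Cofree modules and arcs}

In this section we show how to recognize $\sA(\fB)$ inside its localization.

\subsection{}\label{cofree}
Let $\sT$ be the free graded commutative algebra on the symbols $c_j(t^k)$ and
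$c_j(t^{k-1}dt)$, where $1\leq j\leq r$ and $k\geq1$. They have weight $-k$, and
degrees $0$ and $-1$ respectively. The weight spaces $\sT_{-n}$ are finite dimensional.
All $\sT$-modules below have nonnegative weights. Such a module is \emph{cofree} if it
is of the form $\sT^*\otimes U$, where $\sT^*$ is the graded dual.

For a dg module $M$ put
$$M^\vac=R\on{Hom}_\sT(\BC,M),\qquad F_nM=R\on{Hom}_\sT(\sT/\sT_{<-n},M).$$
The map $F_nM\to M$ is an isomorphism in weights $\leq n$, and
$\on{gr}^F_nM=\sT_{-n}^*\otimes M^\vac$. In each weight $M^\vac$ is given by a finite
Koszul complex. So its formation commutes with colimits, base change and global
sections, and $M^\vac=M$ in weight zero.

\begin{lem}\label{degenerate}
Let $M\to M'$ be a morphism of dg $\sT$-modules. Assume that $H(M')$ is cofree and that
$H(M^\vac)\to H(M'^{\,\vac})$ is injective. Then $H(M)\to H(M')$ is injective. The
spaces $H(F_nM)$ form a filtration of $H(M)$, which is induced from $H(M')$, and whose
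associated graded is $\sT^*\otimes H(M^\vac)$.
\end{lem}

\begin{proof}
A cofree module is injective. Hence $H(F_nM')$ is the submodule of $H(M')$ killed by
$\sT_{<-n}$, and the connecting homomorphisms of the filtration of $M'$ vanish. Suppose
that $H(F_{n-1}M)\to H(F_{n-1}M')$ is injective. Then the connecting homomorphism
$H(\on{gr}^F_nM)\to H(F_{n-1}M)$ vanishes too. The map on $H(\on{gr}_n^F)$ is injective by
assumption, so the map on $H(F_n)$ is injective. The lemma follows by induction.
\end{proof}

\begin{lem}\label{jets}
Let $Y\to C$ be a smooth morphism of smooth affine varieties. Let $v_1,\dots,v_r$ be
commuting vector fields forming a basis of the vertical ones, and let $c_j(\eta)$ act on
$\sA(Y)$ by $\eta v_j$. Then $\sA(Y)$ is cofree, with
$\sA(Y)^\vac=\sA(C)\otimes_{\BC[C]}\BC[Y]$.
\end{lem}

\begin{proof}
To a map $\bD\to Y$ assign its value at the origin and its projection to $C$. By
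smoothness, the resulting morphism of affine graded schemes has a homogeneous section.
Two maps in the same fiber differ by $\exp(\sum u_jv_j)$, for unique functions $u_j$ on
$\bD$ vanishing at the origin. So $\sA(Y)$ is freely generated over
$\sA(C)\otimes_{\BC[C]}\BC[Y]$ by the coefficients of the $u_j$. The generators of $\sT$
are the partial derivatives in these coefficients.
\end{proof}

\begin{lem}\label{integral}
Let $x\in\sA(\fB)[\Delta^{-1}]$. Assume that $e^*(Dx)\in\sA(\fc)$ for every product $D$,
possibly empty, of derivations $\eta v_j$, the case $\eta=1$ included. Then
$x\in\sA(\fB)$.
\end{lem}

\begin{proof}
Otherwise $x=y/\Delta^n$, where $n>0$ and $y\in\sA(\fB)$ is nonzero modulo $\Delta$.
Then $e^*(Dy)\equiv0$ modulo $\Delta$ for all $D$. We work modulo $\Delta$.

By the proof of Lemma~\ref{jets}, some element of $\sT$ takes $y$ to a nonzero element
$\sum a_i\otimes f_i$. Here the $a_i$ belong to a basis of $\sA(\fc)$ over $\BC[\fc]$, and
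the $f_i$ are functions on the divisor $\{\Delta=0\}\subset\fB$. The derivations with
$\eta=1$ act on this element through the action of $v_j$ on the $f_i$. So all vertical
derivatives of the $f_i$ vanish along the section $e$.

The divisor is reduced, since $\varpi$ is smooth. By~\ref{toda}(i), the general fiber
over each component of the discriminant is smooth and connected. Hence all $f_i$ vanish,
a contradiction.
\end{proof}

\section{Orbits and weights}

\subsection{The filtration by orbits}\label{orbits}
The construction of this subsection applies to any connected reductive group. Let
$\OO\subset\Gr_G$ be a $\GO$-orbit. Loop rotation contracts it to a partial flag
variety $G/P$. Let $N$ be the normal bundle of $\OO$. It is a quotient of the trivial
bundle with fiber $\fg(\bF)/\fg(\bO)$.

The complex $\CK$ has an exhaustive increasing filtration by support in orbit closures.
The term corresponding to $\OO$ is the direct image of the dualizing sheaf of
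$I_{\widehat\OO}$, where $\widehat\OO$ is the formal neighborhood of $\OO$ in $\Gr_G$.

Since the action on $\OO$ is transitive, $I_\OO$ is the ordinary smooth family of
stabilizers, and $\pi^!\CO=\CO$ on it. Since $\Gr_G$ is formally smooth, the normal
complex of $I_\OO$ in its formal thickening $I_{\widehat\OO}$ is
$[N\overset{1-g}{\longrightarrow}N]$, in degrees $0$ and $1$. The dualizing sheaf of a
formal thickening is filtered by the symmetric powers of the normal complex
\cite[Chapter 9]{gr2}. Thus the term corresponding to $\OO$ has an exhaustive increasing
filtration with subquotients
\begin{equation}\label{piece}
\pi_*\Big(\Sym^n[N\overset{1-g}{\longrightarrow}N]\big|_{I_\OO}\Big),\qquad n\geq0 .
\end{equation}
We denote by $\CK^w$ the part of $\CK$ of weight $w$. It is a $G$-equivariant complex of
$\BC[G]$-modules.

\begin{lem}\label{weights}
a) $\CK^w=0$ for $w<0$. For each $w$, the complex $\CK^w$ is obtained by shifts, cones and
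colimits from finitely many equivariant perfect complexes on $G$.

b) The Chern character gives an isomorphism $\BC[G]\otimes_{\BC[\fc]}K\simeq\CK^0$.

c) Let $s\in G$ be semisimple, with centralizer $H$. The embedding $\Gr_H\to\Gr_G$ induces
an isomorphism $(\CK_H)_s\simeq(\CK_G)_s$.
\end{lem}

\begin{proof}
a) Loop rotation contracts $I_\OO$ to the variety
$\widetilde G_P=\{(g,x)\in G\times G/P:\ gx=x\}$, by an affine morphism. Let
$p\colon\widetilde G_P\to G$ be the projection. Consider the conormal bundle of
$\widetilde G_P$ in $I_\OO$, and the restriction of $N$. Both have strictly positive
weights, and in each weight both are filtered by bundles associated with
$P$-subquotients of $\fg$.

So \eqref{piece} has nonnegative weights. Its part of weight $w$ has a finite filtration by
shifts of complexes $p_*\mathcal V$, where $\mathcal V$ is associated with an irreducible
$P$-subquotient of $\fg^{\otimes i}$, $i\leq w$. For a given $w$ there are finitely many
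pairs $(P,\mathcal V)$.

b) By the same argument, the contribution of $\OO$ to $\CK^0$ is
$p_*\CO_{\widetilde G_P}$. As is well known, this complex is
$\BC[G]\otimes_{\BC[\fc]}R(L)$, placed in degree zero, where $R(L)$ is the representation
ring of a Levi factor of $P$. The contribution of $\OO$ to $K$ is $R(L)$
\cite[6.1]{bfm}. The Chern character of an equivariant bundle on $\OO$ is the character of
the stabilizer in its fiber. So our map is an isomorphism on the associated graded.

c) The fixed locus $\OO^s=\OO\cap\Gr_H$ is a disjoint union of $H(\bO)$-orbits, whose
normal bundle in $\Gr_H$ is $N^s$. The operator $1-s$ is invertible on the normal bundle
of $\OO^s$ in $\OO$, and on $N/N^s$. So our map is an isomorphism on the fibers at $s$ of
the subquotients~\eqref{piece}.
\end{proof}

\section{Tautological classes and Hodge cohomology}

The graded commutative dg algebra $\varprojlim_ZR\Gamma(I_Z/\GO,\CO)$ acts on $\CK$. The
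compatible classes $c_j(\eta)$ of~\ref{taut} lift to it. Since $\sT$ is free, a choice of
lifts makes $\CK$ a $\sT$-module in equivariant complexes on $\GO$. We fix such a choice,
and use its restrictions for the subgroups of $G$. In this section we compute $\CK^\vac$.

\begin{prop}\label{semisimple}
For a semisimple $s\in G$, the complex $(\CK_s)^\vac$ is concentrated in weight zero.
\end{prop}

\begin{proof}
Let $H$ be the centralizer of $s$. It is connected and has rank $r$, and $s$ acts trivially
on $\Gr_H$. By Lemma~\ref{weights}(c), $H^\bullet(\CK_s)$ is the continuous dual of the
Hodge cohomology of $\Gr_H$. Let $V=\bigoplus V_\zeta$ be the decomposition of a
representation into eigenspaces of $s$. Then $c_V(\eta)$ acts through the nonequivariant
class
$$c^s_V(\eta)=\sum_\zeta\zeta\,c_{V_\zeta}(\eta).$$
Let $\CA$ be the Hodge cohomology of a connected component of $\Gr_H$, and $\CA^0$ its
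part of weight zero. It suffices to show that $\CA^0\otimes\sT\to\CA$ is bijective in each
weight. Indeed, $H^\bullet(\CK_s)$ is then cofree on its part of weight zero.

We begin with the neutral component. It is $\Gr_{H'}\times\Gr_S^0$, where $H'$ is the
universal cover of the derived group and $S$ is the connected center. The second factor is
a formal vector group, with $\dim S$ coordinates in each negative weight. By~\ref{FGT}(II),
$\CA$ is a free graded commutative algebra over the complete local ring $\CA^0$. It has $r$
even and $r$ odd generators in each negative weight. Let $\fm$ be the augmentation ideal
defined by the base point. We must show that the generators of $\sT$ give a basis of
$\fm/\fm^2$ in each negative weight.

By Cartan's formula for the vector field of loop rotation, $B$ is exact on $\fm/\fm^2$ in
nonzero weights. So it maps the even part isomorphically onto the odd part. Since
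$Bc^s_j(t^k)=k\,c^s_j(t^{k-1}dt)$, it is enough to show that for $k\geq1$ the classes
$c_1^s(t^k),\dots,c_r^s(t^k)$ are independent modulo $\fm^2$.

Let $V$ be a complex linear combination of the $V_j$ such that $c_V^s(t^k)\in\fm^2$.
Consider the formal function $\phi(x)=\chi_V(s\exp x)$ on
$\fh/\!/H=\fh'/\!/H'\times\on{Lie}S$. We claim that its differential at the origin
vanishes.

Restrict first to $\Gr_S^0$. By the computation in Lemma~\ref{torus}, $c^s_V(t^k)$ becomes
the linear coordinate of weight $-k$ attached to the covector
$\sum_\chi\chi(s)\,d\chi\in(\on{Lie}S)^*$, the sum being over the weights of $V$. So this
covector is zero. It is the differential of $\phi$ along $\on{Lie}S$.

Now restrict to $\Gr_{H'}$. The infinitesimal translation $t\mapsto t+\varepsilon$ is a
vector field on $\Gr_{H'}$ vanishing at the base point. It induces a derivation $\partial$
of the Hodge cohomology which preserves $\fm$, and hence $\fm^2$. The translation preserves
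$\Lambda_0$, and $c_V$ does not depend on the auxiliary lattice. So
$\partial c^s_V(t^k)=\pm k\,c^s_V(t^{k-1})$. Applying $\partial^k$ we find that
$c^s_V(1)$ is a decomposable element of $H^\bullet(\Gr_{H'},\BC)$.

By the Riemann--Roch theorem for the universal bundle on $\mathbb P^1\times\Gr_{H'}$, the
class $c^s_V(1)$ is, up to sign, the double suspension of
$\phi\in\widehat H^\bullet(BH')$. The double suspension identifies the indecomposables of
$H^\bullet(BH')$ with those of $H^\bullet(\Omega H')=H^\bullet(\Gr_{H'})$. Hence the
differential of $\phi$ along $\fh'/\!/H'$ vanishes as well, and the claim is proved.

The map $x\mapsto s\exp x$ identifies the completion of $\fh/\!/H$ at the origin with the
completion of $\fc$ at the class of $s$. The $\chi_j$ are coordinates on $\fc$. Therefore
$V=0$, and the neutral component is done.

In particular the Hodge cohomology of the neutral component is topologically generated by
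$H$-invariant classes, so $H$ acts on it trivially. Any other component is its translate by
some $t^\lambda$. This translation changes loop rotation by a cocharacter of $H$, so it
preserves weights in Hodge cohomology. By additivity it changes $c^s_V(\eta)$ by a constant,
which is zero in negative weights. So the same conclusion holds for all components.
\end{proof}

\begin{prop}\label{vacuum}
The Chern character gives an isomorphism of equivariant complexes
$\BC[\GO]\otimes_{\BC[\fc]}K\simeq\CK^\vac$. Hence
$$H^\bullet(\GO/\GO,\CK^\vac)=\sA(\fc)\otimes_{\BC[\fc]}K .$$
\end{prop}

\begin{proof}
The part of $\CK^\vac$ of weight zero is $\CK^0$. So Lemma~\ref{weights}(b) provides the
map, and shows that it is an isomorphism in weight zero. All weights are nonnegative. By the
graded Nakayama lemma we may restrict to $G\subset\GO$. Thus we have to show that for $w>0$
the part $\CN$ of weight $w$ in $\CK^\vac|_G$ vanishes.

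A complex of quasicoherent sheaves on a variety vanishes if its fibers at all geometric
points do. Our constructions, and Proposition~\ref{semisimple}, remain valid after
extension of scalars to an algebraically closed field. So it suffices to consider the
fiber at a closed point $s\exp(u)$, where $s$ is semisimple and $u$ is a nilpotent
commuting with $s$.

Pull $\CN$ back along the map $\BA^1\to G$, $x\mapsto s\exp(xu)$. A Jacobson--Morozov
cocharacter for $u$ in the centralizer of $s$ makes the result a complex of graded
$\BC[x]$-modules, with $x$ of positive degree. The complex $\CN$ is built, by finite
Koszul complexes, from tensor products of $\CK^0,\dots,\CK^w$ with finite dimensional
representations of $G$. By Lemma~\ref{weights}(a), its pullback is obtained by shifts, cones
and colimits from finitely many graded perfect complexes. Hence its grading is bounded
below. Its fiber at $x=0$ vanishes by Proposition~\ref{semisimple}. By the graded Nakayama
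lemma the pullback vanishes, and so does its fiber at $x=1$.

The last assertion follows from Proposition~\ref{base}, since $K$ is free over $\BC[\fc]$.
\end{proof}

\section{Hochschild homology and arcs}

We now prove Theorems~\ref{main} and~\ref{fibers}.

\subsection{Localization}\label{loc}
Let $\mathcal M$ be the Hochschild homology of the derived category of $\TO$-equivariant
coherent sheaves on $\Gr_G$. By~\ref{trace}, $\mathcal M=H^\bullet(\TO/\TO,\CK_G)$.
Convolution makes it an $\CH_T$--$\CH_G$-bimodule. Let $\mathbf 1\in\mathcal M$ be the class
of the skyscraper sheaf at the base point. The map $x\mapsto\mathbf 1\star x$ is induced by
restriction of equivariance. The map $y\mapsto y\star\mathbf 1$ is induced by the direct
image under $\Gr_T\to\Gr_G$.

The second map becomes bijective after inverting $\Delta$. Indeed, the cone of
$\CK_T\to\CK_G|_\TO$ has nonnegative weights. Its fibers at all geometric points of
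$T^{reg}$ vanish by Lemma~\ref{weights}(c). So it vanishes after inverting $\Delta$, by the
graded Nakayama lemma.

We can therefore define
$$\Phi\colon\CH_G\to\CH_T[\Delta^{-1}]=\sA(\LT\times T^{reg}),\qquad
\Phi(x)\star\mathbf 1=\mathbf 1\star x .$$
This is an algebra homomorphism, because the two actions on $\mathcal M$ commute. By
functoriality $\Phi$ has the following further properties.
\begin{itemize}
\item It commutes with $B$, with $R\Gamma$, and with all the classes $c_j(\eta)$.
\item It is linear over $\sA(\fc)$.
\item On Chern characters it is the embedding $K\subset\BC[\LT\times T^{reg}]$
of~\ref{toda}.
\item Its image is $W$-invariant.
\end{itemize}
The group $W$ acts freely on $T^{reg}$. So the image of $\Phi$ lies in
$\sA(\LT\times T^{reg})^W=\sA(\fB)[\Delta^{-1}]$.

\subsection{The proof of Theorem~\ref{main}}\label{proofmain}
Let $x\in\CH_G$, let $c$ be a product of tautological classes, and let $D$ be the
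corresponding product of derivations $\eta v_j$. By Lemma~\ref{torus}(b,c),
$$e^*(D\,\Phi(x))=R\Gamma(c\cdot x)\in HH_\bullet(\Rep\GO)=\sA(\fc).$$
Lemma~\ref{integral} shows that $\Phi(\CH_G)\subset\sA(\fB)$.

The map $\Phi$ is induced by a morphism of dg $\sT$-modules
$$M=R\Gamma(\GO/\GO,\CK_G)\longrightarrow M'=R\Gamma(\TO/\TO,\CK_G)[\Delta^{-1}].$$
By Lemmas~\ref{torus} and~\ref{jets}, $H(M')$ is cofree, and
$H(M'^{\,\vac})=\sA(T^{reg})\otimes\BC[\LT]$. By Proposition~\ref{vacuum},
$H(M^\vac)=\sA(\fc)\otimes_{\BC[\fc]}K$. The map between these two spaces is the natural
embedding.

So Lemma~\ref{degenerate} applies. It shows that $\Phi$ is injective. It also shows that,
for the filtration induced from $H(M')$, the image of $\Phi$ has the associated graded
$$\sT^*\otimes\big(\sA(\fc)\otimes_{\BC[\fc]}K\big).$$
By Lemma~\ref{jets} and~\ref{toda}(iii), the submodule $\sA(\fB)\subset H(M')$ has the same
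associated graded. It contains the image of $\Phi$, and the filtration is finite in each
weight. Hence $\Phi(\CH_G)=\sA(\fB)$.

This proves b), and a) follows. Part c) follows from Lemma~\ref{torus}(a), since $\Phi$
commutes with $B$. \qed

\subsection{The proof of Theorem~\ref{fibers}}
Choose a homogeneous basis of $\sT^*\otimes K$ over $\BC[\fc]$. By~\ref{proofmain}, a basis
element lying in $\sT^*_{-n}\otimes K$ lifts to $H(F_nM)\subset\CH_G$. The lifts $b_i$ form
a basis of $\CH_G$ over $\sA(\fc)$. They define a morphism of equivariant complexes
$$\bigoplus_i\CO_\GO[-\deg b_i]\longrightarrow\CK$$
compatible with the filtration $F$. By Proposition~\ref{vacuum} it is an isomorphism on the
associated graded, and hence an isomorphism.

It follows that for any $g\in\GO$ the restrictions of the $b_i$ form a basis of
$H^\bullet(\CK_g)$. The restriction map $\CH_G\to H^\bullet(\CK_g)$ is $\sA(\fc)$-linear.
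On its target, functions on $J\fc$ act by evaluation at $a$, and forms of positive degree
act by zero. So restriction induces an isomorphism
$$H^\bullet(\Gr_G^g,\omega)\simeq\sA(\fB)\otimes_{\sA(\fc)}\BC_a
=\Omega^\bullet\big(\fB_a(\bO)\big).$$
The last assertion of the theorem follows by duality. \qed

\end{document}
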